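\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cU}{\mathcal U}
\newcommand{\fB}{\mathfrak B}
\newcommand{\drar}{\dashrightarrow}
\newcommand{\GMM}{\mathrm{GMM}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\mult}{mult}
\newcommand{\step}[2]{\par\medskip\noindent{\bf Step #1.} {\it #2}\par}

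\begin{document}

\title{Boundedness of fibered Calabi--Yau varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove boundedness, in every dimension, for irreducible Calabi--Yau varieties with a fibration whose general fiber is covered by a product of an abelian variety, hyperk\"ahler manifolds with $b_2\ge5$, and members of a bounded family of Calabi--Yau manifolds satisfying the cone conjecture. No section and no bound on a polarization is assumed. We also show that a set of irreducible Calabi--Yau $n$-folds is birationally bounded if and only if its members are birationally fibered in curves of bounded genus. The recently announced existence of good minimal models is used in the first result when the base has dimension at least $4$, and in the second when $n\geq5$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

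All varieties are defined over $\C$.

By a \emph{Calabi--Yau variety} we mean a projective $\Q$-factorial terminal variety $X$ of dimension $n\ge3$ with $K_X\sim0$ and $h^i(\mathcal O_X)=0$ for $0<i<n$. It is \emph{irreducible} if this vanishing holds on all its quasi-\'etale covers, and \emph{strict} if it is smooth and simply connected. Reid and Yau asked whether such varieties have finitely many topological types. Most of what is known concerns varieties with a \emph{fibration}, that is, a contraction $X\to Y$ with $0<\dim Y<n$.

Gross \cite{Gro94} bounded elliptic Calabi--Yau threefolds over rational surfaces birationally. Filipazzi, Hacon and Svaldi \cite{FHS} then proved that all elliptic Calabi--Yau threefolds are bounded. In higher dimension, elliptic Calabi--Yau manifolds with a rational section were bounded up to flops in \cite{BDS}. Engel, Filipazzi, Greer, Mauri and Svaldi \cite{EFGMS} proved birational boundedness when the fibers are abelian, or symplectic of a fixed deformation type. They obtained boundedness for fibered threefolds and for abelian fibrations over bases of Fano type. Filipazzi and Xu \cite{FX} bounded elliptic fourfolds not of product type. For arbitrary fibers, Jiang, Jiao and Zhu \cite{JJZ} proved boundedness in codimension $1$ when $X$ is assumed to carry a divisor of bounded positive volume on the fibers. They proved boundedness over a bounded base when this divisor is relatively ample and the fibers have irregularity zero.

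We treat all three kinds of Beauville--Bogomolov factors together, with no hypothesis on polarizations.

\begin{definition}
A \emph{Morrison family} $\cZ$ is a smooth projective morphism onto a scheme of finite type, possibly empty, whose closed fibers $Z$ are strict Calabi--Yau manifolds satisfying the following form of the cone conjecture: the ample cone of $Z$ is covered by the $\Aut(Z)$-translates of a cone spanned by finitely many semiample classes.

A fibration is \emph{of type $\cZ$} if its very general fiber has a finite \'etale cover which is a product of an abelian variety, hyperk\"ahler manifolds with $b_2\ge5$, and fibers of $\cZ$. Any of these factors may be absent.
\end{definition}

Every known hyperk\"ahler manifold has $b_2\geq7$. In a given dimension, the strict Calabi--Yau manifolds of Picard rank $1$ and bounded degree form a Morrison family.

Let $\GMM_m$ be the statement that every projective log canonical pair $(V,\Delta)$ with $\dim V\le m$ and $K_V+\Delta$ pseudo-effective has a good minimal model. It is classical for $m\le3$, and a proof for all $m$ is given in the preprint \cite{OAI}. As that work is very recent, we record exactly where it is needed.

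\begin{theorem}\label{main}
Fix $n\ge3$ and a Morrison family $\cZ$. Let $\mathfrak F^n_{\cZ}$ be the set of fibrations $X\to Y$ of type $\cZ$ such that $X$ is a Calabi--Yau $n$-fold and $Y$ is rationally connected or has dimension at most $2$.
\begin{enumerate}
\item The varieties $X$ are bounded in codimension $1$.
\item If $\GMM_m$ holds, then the fibrations in $\mathfrak F^n_{\cZ}$ with $\dim Y\le m$ form a bounded family.
\end{enumerate}
In particular, granting \cite{OAI}, the whole set $\mathfrak F^n_{\cZ}$ is bounded.
\end{theorem}

The case $n=3$, $\dim Y=2$ is the main theorem of \cite{FHS}. The condition on $Y$ is automatic when $X$ is irreducible. For abelian or K3 fibers, part (2) can also be approached by combining \cite{EFGMS} with Xu's theorem on rationally connected Calabi--Yau pairs \cite{Xu}. For mixed fibers, even part (1) appears to be new. The preprint \cite{EM} is used only for hyperk\"ahler factors of dimension at least $4$.

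\begin{corollary}\label{cor}
Assume $\GMM_m$. Consider the irreducible Calabi--Yau $n$-folds fibered over a base of dimension at most $m$, with general fiber a curve, a surface, or an \'etale quotient of a product of abelian varieties and hyperk\"ahler manifolds with $b_2\ge5$. They form a bounded family and have finitely many topological types.
\end{corollary}

Our second result replaces curves of genus $1$ by curves of any genus. The \emph{fibering genus} of $X$ is the least geometric genus of the general fiber of a dominant rational map $X\drar Z$ whose general fiber is an irreducible curve.

\begin{theorem}\label{genus}
Fix $n\geq 3$ and assume $\GMM_{n-1}$. A set of irreducible Calabi--Yau $n$-folds is birationally bounded if and only if the fibering genus is bounded on it.

Moreover, for every $v>0$, the irreducible Calabi--Yau $n$-folds admitting a rational fibration whose general fiber is of general type, of positive dimension and of volume at most $v$, are birationally bounded.
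\end{theorem}

The closest earlier result we know for genus at least $2$ is due to Ein and Lazarsfeld \cite{EL}: the fibering genus of a K3 surface of Picard rank $1$ grows with the degree.

\begin{example}
Elliptic K3 surfaces are fibered over $\PP^1$ and are unbounded, so Theorem~\ref{main} needs the vanishing of $H^2(X,\mathcal O_X)$. The products of a fixed K3 surface with an arbitrary projective K3 surface have bounded fibering genus and are not birationally bounded, so Theorem~\ref{genus} does not extend to all varieties with $K_X\sim0$.
\end{example}

We do not prove that all fibered Calabi--Yau manifolds are bounded. Given $\GMM_{n-1}$, Theorem~\ref{main} reduces this, for strict $n$-folds, to three questions in dimension less than $n$: boundedness of strict Calabi--Yau manifolds, the cone conjecture for them, and the nonexistence of hyperk\"ahler manifolds with $b_2\le4$.

\subsection*{Strategy of proof}
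Let $X\to Y$ be a fibration over a bounded base, with general fiber $F$, and let $L$ be ample on $X$. We show that:
\begin{itemize}
\item[(i)] $L|_F$ lies in a cone spanned by monodromy invariant semiample classes of bounded degree (\S\ref{s3});
\item[(ii)] a bounded multiple of their sum comes from a divisor on $X$ (\S\ref{s4}); and
\item[(iii)] $X$ is then a fiber of one of finitely many log canonical models of a fixed family (\S\ref{s5}).
\end{itemize}
The base is bounded using \cite{Bir23} and \cite{Xu}. For Theorem~\ref{genus}, we show in \S\ref{s6} that a fibration with bounded fibers of general type can be replaced by one with larger bounded fibers.

Several ideas come from earlier work. Zarhin's trick was applied to this problem in \cite{EFGMS}. The reduction theory in (i) is that of the known cases of the cone conjecture \cite{PS,MY,Loo}. Step (ii) is a variant, valid for any smooth fiber, of the finiteness of Tate--Shafarevich groups in \cite{Gro94,EFGMS}. Classifying maps are bounded through the Hodge bundle as in \cite{EFGMS,JJZ}. Step (iii) combines Kawamata's use of translations \cite{Kaw97,FHS} with the polytopes of boundaries used in \cite{JJZ}. The positivity argument of \S\ref{s6} goes back to Viehweg and Koll\'ar.

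\section{Preliminaries}

\subsection{Terminology and conventions}
We use the notions of boundedness, birational boundedness and boundedness in codimension $1$ of \cite[\S2]{FHS}. By Noetherian induction, we may always replace a parameter space by a dense open subset or by a finite \'etale cover. A \emph{rational fibration} is a dominant map $X\drar Z$ with irreducible general fiber of positive dimension; here $Z$ may be a point.

We write $N^1(F)$ for the N\'eron--Severi group modulo torsion. A class is \emph{semiample} if a positive multiple is the class of a globally generated line bundle.

Let $f\colon X\to Y$ be a fibration with smooth generic fiber $X_\eta$. We write $F$ for a very general fiber and $d=\dim F$. The monodromy action on $N^1(F)$ is the Galois action on $N^1(X_{\bar\eta})$, so it preserves ample and semiample classes. A class is \emph{invariant} if it is fixed by monodromy. Suppose that $X$ has rational singularities and $h^2(\mathcal O_X)=0$. Then, by the theorem of the fixed part, every invariant class in $H^2(F,\Q)$ is the restriction of a $\Q$-divisor on a resolution of $X$.

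If $F$ is a projective manifold with $K_F\equiv0$, then $\Aut^0(F)$ is an abelian variety. For $A$ ample, the map $x\mapsto x^*A-A$ is an isogeny $\Aut^0(F)\to\Pic^0(F)$.

\subsection{Fibrations over a bounded base}\label{cbf}
A smooth projective family of manifolds with $K\equiv0$ has a Hodge $\Q$-line bundle $\lambda$. The curvature of its $L^2$ metric is the Weil--Petersson form, which is semipositive, and positive where the Kodaira--Spencer map is injective. On a normal crossing compactification of the base, $\lambda$ has a nef extension whose intersection numbers are integrals of this form.

If $K_X\sim_{\Q,Y}0$, the canonical bundle formula \cite{FM,Amb} gives
\[K_X\sim_\Q f^*(K_Y+B+M).\]
The coefficient of a prime divisor $D$ in $B$ is $1-t_D$, where $t_D$ is the log canonical threshold of $f^*D$ over the generic point of $D$. The degree of $M$ on a general complete intersection curve is the integral of the curvature of $\lambda$.

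\begin{definition}
Let $\fB(n,c)$ be the set of fibrations $f\colon X\to Y$ such that:
\begin{enumerate}
\item $X$ is a projective canonical $n$-fold, $h^1(\mathcal O_X)=h^2(\mathcal O_X)=0$, $X_\eta$ is smooth, and $K_X\sim_{\Q,Y}0$;
\item $Y$ has a very ample divisor $H$ with $H^{\dim Y}\le c$ and $(K_Y+B+M)\cdot H^{\dim Y-1}\le c$; and
\item $t_D\ge1/c$ for every prime divisor $D\subset Y$.
\end{enumerate}
Here $c$ is a positive integer, and degrees on $Y$ are taken with respect to $H$.
\end{definition}

On $\fB(n,c)$ the degrees of $B$ and $M$ are nonnegative and have bounded sum. The nonzero coefficients of $B$ are bounded away from $0$ by the ACC for log canonical thresholds \cite{HMX14}. So the support of $B$ also has bounded degree.

\subsection{Maps to quotient stacks}
A separated Deligne--Mumford stack of finite type has a finite stratification by stacks $[T/\Gamma]$, with $T$ a smooth affine variety and $\Gamma$ a finite group \cite[Th\'eor\`eme 6.1]{LM}. A $\C(Y)$-point of $[T/\Gamma]$ consists of a possibly disconnected $\Gamma$-cover $\widetilde Y\to Y$ and an equivariant map $\widetilde Y\drar T$.

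\begin{lemma}\label{stack}
Let a finite group $\Gamma$ act on a quasi-projective scheme $T$, and fix an embedding $T/\Gamma\subset\PP^N$. Consider normal projective varieties $Y$ of bounded dimension and degree, with a $\C(Y)$-point $\xi$ of $[T/\Gamma]$. Assume that $Y\drar\PP^N$ is given by a linear system of bounded degree, and that the branch divisor of $\widetilde Y\to Y$ has bounded degree.

Then there are a projective family $\cY\to S$ of finite type, an open set $\cU\subset\cY$ and a morphism $\cU\to[T/\Gamma]$ such that each $(Y,\xi)$ is obtained by restricting to the generic point of a fiber $\cY_s$.
\end{lemma}

\begin{proof}
The complements $U\subset Y$ of the singular locus and the branch divisor form a bounded family, and the cover is \'etale over $U$ by purity. After stratifying, this family is topologically locally trivial. Each $U$ has finitely many \'etale $\Gamma$-covers. After a finite base change and further stratification, all of them are obtained by spreading out those of a geometric generic fiber. Thus the covers $\widetilde Y\to Y$ are bounded. The maps $\widetilde Y\drar T$ have bounded degree, so they are bounded too, and equivariance is a closed condition.
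\end{proof}

The boundary of $T/\Gamma$ in $\PP^N$ is cut out by forms of fixed degree. Hence, for a map $Y\drar T/\Gamma$ of bounded degree, the prime divisors sent to the boundary have bounded total degree.

\section{Invariant divisor classes on the fiber}\label{s3}

\begin{definition}
Let $L$ be an ample divisor on $X$. A \emph{$c$-decomposition} of $L$ is an expression $L|_F\equiv\sum_{i=1}^ra_ie_i$, where the $a_i$ are positive rational numbers, the $e_i\in N^1(F)$ are invariant and semiample, $r\le c$, and $(\sum e_i)^d\le c$.
\end{definition}

The class $\sum e_i$ is then ample. No bound on the $a_i$ is required.

\begin{lemma}\label{period}
Let $\Gamma$ be $\mathrm{Sp}_{2g}(\Z)$, or the group $\mathrm O^+(\Lambda)$ of a lattice of signature $(2,k)$. Let $\mathcal D$ be its period domain and $\lambda$ the Hodge line bundle. Fix $c$. Consider smooth projective morphisms $V\to C$ with connected fibers onto a smooth curve, together with a variation of Hodge structure on $V$ with period domain $\mathcal D$ and monodromy $\rho\colon\pi_1(V)\to\Gamma$. Assume that the period map is constant on the fibers and that $\int_Cc_1(\lambda)\le c$.

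Then the groups $\rho(\pi_1(V))$ fall into finitely many conjugacy classes in $\Gamma$.
\end{lemma}

\begin{proof}
If the period map is constant, the group is finite, and an arithmetic group has finitely many conjugacy classes of finite subgroups.

Otherwise, fix a neat normal subgroup $\Gamma'\subset\Gamma$ of finite index and put $T=\Gamma'\backslash\mathcal D$. Let $V'\to V$ be the cover given by $\rho^{-1}(\Gamma')$, with Galois group $Q\subset\Gamma/\Gamma'$. The period map $V'\to T$ is algebraic and $Q$-equivariant. It factors through the curve $C'$ in the Stein factorization of $V'\to C$. Let $E$ be the normalization of the closure of its image in $T$.

Since $\lambda$ is ample on the Baily--Borel compactification, the degree of $E$ and the degree of $C'\to E$ are bounded. So the $Q$-equivariant maps $E\to T$ form a bounded family. By generic topological triviality, the images of the orbifold fundamental groups $\pi_1([E/Q])$ in $\pi_1([T/Q])\subset\Gamma$ fall into finitely many conjugacy classes. These images are finitely generated. They contain the image of $\pi_1(V)=\pi_1([V'/Q])$ with index at most $\deg(C'\to E)$. A finitely generated group has finitely many subgroups of bounded index, so the lemma follows.
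\end{proof}

\begin{proposition}\label{decomp}
Fix $n$, $c$ and a Morrison family $\cZ$. There is $c'$ such that, for every $f\in\fB(n,c)$ of type $\cZ$, every ample divisor $L$ on $X$ has a $c'$-decomposition.
\end{proposition}

\begin{proof}
We use the following facts on hyperk\"ahler manifolds $R$ with $b_2\ge5$ and $\dim R<n$. They are classical for K3 surfaces.
\begin{itemize}
\item There are finitely many deformation types, and nef line bundles are semiample \cite[Theorem 1.1 and Corollary 1.3]{EM}; the finiteness builds on \cite{EFGMS}.
\item The kernel of the action of $\Aut(R)$ on $H^2(R,\Z)$ is finite and deformation invariant \cite[Theorem 2.1]{HT}.
\item Let $q$ be the Beauville--Bogomolov form. The ample cone is a chamber cut out of the positive cone by hyperplanes $z^\perp$, with $z\in N^1(R)$ and $-\beta\le q(z)<0$, where $\beta$ depends only on the deformation type \cite{AV}.
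\end{itemize}

\step{1}{We reduce to a statement about a single factor.}
By \cite{Bea}, we can write $F=(A\times R')/G$, where $A$ is abelian, $R'$ is the product of the simply connected factors, and $G$ acts freely and embeds in $\mathrm{GL}(H^1(A,\Z))\times\Aut(R')$. The image of $G$ in $\mathrm{GL}(H^1(A,\Q)\oplus H^2(R',\Q))$ has bounded order by Minkowski's theorem. The kernel preserves the factors of $R'$ and acts trivially on their $H^2$. So it has bounded order, by the second fact above and by the boundedness of $\cZ$.

Thus $|G|\le k$ with $k$ bounded. The $k!$-th powers in $\pi_1(F)$ generate a characteristic subgroup of bounded index contained in $\pi_1(A)$. Replacing $A$ by an isogenous variety, we obtain a characteristic cover $\nu\colon\widetilde F=A\times R'\to F$ of bounded degree.

Let $U_0\subset Y_{\rm reg}$ be a dense open set over which $f$ is smooth. Let $C$ be the intersection of $U_0$ with a very general complete intersection curve, and put $V=f^{-1}(C)$ and $\Pi=\pi_1(V)$. The family $V\times_CV\to V$ has a section, so $\nu$ extends to a family of covers over $V$. Hence $\Pi$ acts on $H^*(\widetilde F,\Z)$, with $\pi_1(F)$ acting by deck transformations. As $\pi_1(C)\to\pi_1(U_0)$ is onto, $H^2(\widetilde F,\Q)^\Pi$ is the invariant part of $H^2(F,\Q)$. It therefore consists of divisor classes.

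The product decomposition of $\widetilde F$ is canonical and persists under deformation. So $\Pi$ permutes the summands of $H^2(\widetilde F,\Q)=\bigoplus_RH^2(R,\Q)$, where $R$ runs over $A$ and the simply connected factors. Let $\Pi_R$ be the stabilizer of $R$; its index is at most $d$. Let $N_R$ be the lattice of $\Pi_R$-invariants in $H^2(R,\Z)$ modulo torsion. Summing over $\Pi/\Pi_R$ shows that $N_R\subset N^1(R)$. The component $L_R$ of $\nu^*(L|_F)$ is an ample class in $N_R$.

It suffices to prove the following for each $R$:
\begin{itemize}
\item[$(*)$] $L_R$ is a positive rational combination of boundedly many semiample classes in $N_R$ whose sum has bounded volume.
\end{itemize}
Indeed, choose one $R$ in each orbit, sum the classes in $(*)$ over $\Pi/\Pi_R$, and apply $\nu_*$. Since $\nu^*\nu_*$ is the sum over the deck group, the resulting classes are invariant and semiample, and they give a $c'$-decomposition.

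Let $V_R\to V$ be the cover given by $\Pi_R$, with Stein factorization $V_R\to C_R\to C$. The $L^2$ norm of a volume form on $\widetilde F$ is the product of the norms on the factors. So the Weil--Petersson form of $f$ is locally a sum of semipositive forms, one for each factor. By \S\ref{cbf}, the Hodge bundle $\det H^{1,0}(A)$, and the Hodge bundle $H^{2,0}(R)$ for $R$ hyperk\"ahler, have bounded degree on the corresponding curve $C_R$.

\step{2}{We prove $(*)$ for the abelian factor.}
Put $\Lambda=H_1(A,\Z)$. By Zarhin's trick, the variation $(\Lambda\oplus\Lambda^\vee)^{\oplus4}$ has a principal polarization. Its Hodge degree is $8$ times that of $\Lambda$. By Lemma~\ref{period}, its monodromy group is one of finitely many, up to conjugacy. By Deligne's semisimplicity theorem, each of these groups spans an order in a semisimple $\Q$-algebra, and $\Lambda$ is a lattice over that order. By the Jordan--Zassenhaus theorem there are finitely many such lattices of a given rank. So there are finitely many possibilities for $N_A$ with its top intersection form.

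The cone $\mathcal C$ of ample classes in $N_A\otimes\mathbb R$ is a connected component of the set where this form is nonzero. Hence there are finitely many triples consisting of $N_A$, the form and $\mathcal C$. For each triple, fix one $A$ realizing it.

The algebra of elements of $\mathrm{End}(A)_\Q$ commuting with $\Pi$ is stable under the Rosati involution of $L_A$, and $N_A\otimes\Q$ is its space of symmetric elements. So $\mathcal C$ is a self-dual homogeneous cone, on which the automorphisms of $A$ commuting with $\Pi$ act as an arithmetic group. By \cite[II.4]{AMRT}, the translates of one rational polyhedral cone in $\overline{\mathcal C}$ cover $\mathcal C$. The group preserves the intersection form, and nef classes on an abelian variety are semiample. This proves $(*)$.

\step{3}{We prove $(*)$ for a hyperk\"ahler factor.}
Put $\Lambda=H^2(R,\Z)$ and $N=N_R$. By the four squares theorem there is $w=(w_1,\dots,w_4,1)\in\Z^5$ with $w\cdot w=q(L_R)$. Let $\Pi_R$ act trivially on $\Z^5$. The vector $u=L_R+w\in\Lambda\oplus\Z^5(-1)$ is invariant and isotropic, and has product $-1$ with the last basis vector. So $\Lambda'=u^\perp/\Z u$ has signature $(2,b_2(R)+1)$ and, up to sign, the same discriminant as $\Lambda$. There are finitely many such lattices.

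The lattice $\Lambda'$ carries a polarized variation of Hodge structure with the same $H^{2,0}$ as $\Lambda$. By Lemma~\ref{period}, the image of $\Pi_R$ in $\mathrm O^+(\Lambda')$ is one of finitely many groups, up to conjugacy. By semisimplicity, there are a bounded integer $k>0$ and an element $\theta\in\Z[\Pi_R]$ acting on $\Lambda'_\Q$ as $k$ times the projection onto the invariants. We have
\[\Lambda'_\Q\simeq L_R^\perp\oplus\Q^4,\qquad \Lambda_\Q=L_R^\perp\oplus\Q L_R.\]
So $\theta$ acts on $\Lambda$ as $k$ times the projection onto $N_\Q$. Hence $k\Lambda\subset N\oplus N^\perp$, and the discriminant of $N$ is bounded. Thus $N$ is one of finitely many hyperbolic lattices.

Let $z^\perp$ be a wall of the ample cone and put $\delta=\theta z\in N$. Then $z^\perp$ and $\delta^\perp$ agree on $N$. By the Hodge index theorem $q(z-\delta/k)\le0$, so $q(\delta)\ge-\beta k^2$.

Choose a rational polyhedral cone $P$ in the closed positive cone of $N$ whose $\mathrm O^+(N)$-translates cover the positive cone. Only finitely many hyperplanes $\delta^\perp$, with $\delta\in N$ and $-\beta k^2\le q(\delta)<0$, meet $P$ inside the positive cone \cite[Proposition 3.4]{MY}. Subdivide $P$ along all of them. The class $L_R$ lies in the relative interior of a translate of a cone of the subdivision, and this relative interior meets no wall. So its generators are nef, hence semiample. Their sum has bounded volume by the Fujiki relation.

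\step{4}{We prove $(*)$ for a fiber of $\cZ$.}
We may assume that the base of $\cZ$ is irreducible. The geometric generic fiber is abstractly isomorphic to a very general closed fiber. So its ample cone $\mathcal C$ is covered by $\Gamma_0\cdot P$, where $\Gamma_0$ is the image of its automorphism group and $P$ is spanned by finitely many semiample classes. The group $\Gamma_0$ is finitely generated \cite[Corollary 4.15]{Loo}.

After a finite base change and shrinking, $N^1$ is constant in the family, the generators of $\Gamma_0$ come from automorphisms of the family, and the generators of $P$ are relatively semiample. Then $\mathcal C$ lies in the nef cone of every fiber. Since ampleness is open, $\mathcal C$ is the ample cone of every fiber.

After an automorphism of $R$, we may assume that $L_R\in P$. By the Siegel property \cite[Theorem 3.8]{Loo}, only finitely many lattice automorphisms $\gamma$ preserving $\mathcal C$ satisfy $\gamma P\cap P\cap\mathcal C\ne\emptyset$. The image of $\Pi_R$ fixes $L_R$, so it lies in this finite set. The sums over this image of the generators of $P$ are invariant and semiample, and they belong to a finite list. Averaging an expression of $L_R$ in the generators of $P$ proves $(*)$.
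\end{proof}

\section{Lifting polarizations}\label{s4}

In this section we consider fibrations $f\in\fB(n,c)$ together with an invariant ample class $e\in N^1(F)$ with $e^d\le c$. The pairs $(F,e)$ are bounded by the theorem of Koll\'ar and Matsusaka. After multiplying $e$ by the order of the torsion of $\mathrm{NS}(F)$ and enlarging $c$, we regard $e$ as an invariant element of $\mathrm{NS}(F)$. Put $K=\C(Y)$. For a prime divisor $D\subset Y$, let $\mathcal O_D^{sh}$ be the strict henselization of $\mathcal O_{Y,D}$ and $K_D$ its fraction field.

Let $\mathcal M$ be the moduli stack of projective $d$-dimensional manifolds with numerically trivial canonical class, together with an ample element of the Picard scheme of volume at most $c$. It is a separated Deligne--Mumford stack of finite type \cite{Vie}. Algebraically equivalent ample line bundles on $F$ are translates of each other. So $(X_\eta,e)$ defines a $K$-point of the coarse space, although perhaps not of $\mathcal M$.

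On a stratum $[T/\Gamma]$ of $\mathcal M$, the Kodaira--Spencer map is generically injective. So $\lambda$ is big on a normal crossing compactification of $T$. We refine the stratification so that $\lambda$ is the sum of an ample $\Q$-divisor and an effective $\Q$-divisor disjoint from $T$.

\begin{lemma}\label{good}
Let $[T/\Gamma]$ be the stratum containing $(X_{\bar\eta},e)$.
\begin{enumerate}
\item The map $Y\drar T/\Gamma$ has bounded degree.
\item For every prime divisor $D$ outside a divisor of bounded degree, the generic point of $D$ maps to $T/\Gamma$, and $X_\eta$ has a smooth projective model over $\mathcal O_D^{sh}$ on which $e$ is relatively ample.
\end{enumerate}
\end{lemma}

\begin{proof}
A general complete intersection curve in $Y$ has a cover of degree at most $|\Gamma|$ which maps rationally to $T$. The degree of $\lambda$ on this cover is at most $|\Gamma|\deg M$. This proves (1).

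For (2), discard the components of $B$ and the divisors sent to the boundary of $T/\Gamma$. Their total degree is bounded. Let $D$ be any other prime divisor. Since $T\to T/\Gamma$ is finite, $X_\eta$ has a smooth model $\mathcal F$, with $e$ relatively ample, over a finite extension $\mathcal O'$ of $\mathcal O_D^{sh}$. The extension is cyclic and totally ramified. Its Galois group acts on $\mathcal F$ by the theorem of Matsusaka and Mumford.

Let $X'$ be the base change of $X$ to $\mathcal O'$. As $t_D=1$, its central fiber $X'_0$ is reduced and $(X',X_0')$ is log canonical. The divisors $K_{X'}+X'_0$ and $K_{\mathcal F}+\mathcal F_0$ are $\Q$-linearly trivial. So their pull-backs to a common model differ by a multiple of the central fiber. This multiple is zero, because both pairs are log canonical and both have a log canonical place over the closed point.

Since $(\mathcal F,\mathcal F_0)$ is plt, it follows that $X'_0$ is birational to $\mathcal F_0$. The Galois group acts trivially on $X_0'$, hence on $\mathcal F_0$. The quotient of $\mathcal F$ is then the required smooth model.
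\end{proof}

\begin{proposition}\label{lift}
There is a bounded integer $k>0$ such that $ke$ is the class of a line bundle on $X_\eta$.
\end{proposition}

\begin{proof}
Put $P=\Pic^0_{X_\eta/K}$, and let $\tau\in H^1(K,P)$ be the class of the component $\Pic^e$ of the Picard scheme. It suffices to bound the order $k$ of $\tau$. Indeed, $\Pic^{ke}$ then has a $K$-point. The Brauer class which obstructs its coming from a line bundle is killed by $h^0(F,ke)$. This number is bounded, and it is positive once $k$ is replaced by a bounded multiple.

\step{1}{We bound the local system of $P$.}
The class $e$ induces a polarization of bounded degree on $P$. The map from $Y$ to the coarse moduli space of polarized abelian varieties factors through $T/\Gamma$, so it has bounded degree. By Lemma~\ref{good}, the level $3$ cover has branch divisor of bounded degree.

By Lemma~\ref{stack}, $P$ extends to an abelian scheme over an open set $U\subset Y_{\rm reg}$, and the triples $(Y,U,P)$ are bounded. Let $\Lambda$ be the local system of lattices of $P$; it extends $R^1f_*\Z$. For each divisorial component $D$ of $Y\setminus U$, let $\gamma_D$ be a small loop around $D$. The data $(U,\Lambda,\{\gamma_D\})$ have finitely many topological types.

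\step{2}{We find a bounded $k_0$ such that $k_0\tau$ is trivial over every $K_D$.}
Sending a line bundle $A$ to the Albanese class of the zero-cycle $c_1(A)^d$ gives a Galois equivariant map $\Pic^e\to\Alb^{e^d}$. Its linear part $\psi\colon P\to\Alb^0$ is induced by $d\,e^{d-1}\colon H^1(F)\to H^{2d-1}(F)$. By hard Lefschetz, $\psi$ is an isogeny, and its degree is bounded. We have $\psi_*\tau=(e^d)[\Alb^1]$.

A component of $f^*D$ dominating $D$ has multiplicity at most $1/t_D\le c$. So $X_\eta$ has a point over an extension of $K_D$ of degree at most $c$. We may take $k_0=c!\deg\psi$.

\step{3}{We represent a bounded multiple of $\tau$ by a rational class which vanishes on the loops $\gamma_D$.}
The Kummer sequence reads
\begin{equation}\label{kummer}
0\to P(K)\otimes\Q/\Z\to H^1(K,\Lambda_\Q/\Lambda)\to H^1(K,P)\to0.
\end{equation}
Lift $k_0\tau$ to a class $\beta$ in the middle group. The N\'eron model shows that $P(K_D)$ has a divisible subgroup of finite index, so $P(K_D)\otimes\Q/\Z=0$. Hence $\beta$ vanishes over every $K_D$. By purity, $\beta$ comes from $H^1(U,\Lambda_\Q/\Lambda)$, and it vanishes on every $\gamma_D$.

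Let $k_1$ be the order of the torsion of $H^2(U,\Lambda)$. Then $k_1\beta$ is the image of some $\alpha\in H^1(U,\Lambda_\Q)$. Consider the restriction map
\[\res\colon H^1(U,\Lambda_\Q)\to\bigoplus_DH^1(\gamma_D,\Lambda_\Q).\]
The element $\res\alpha$ lies in the lattice $J$ which is the image of $\bigoplus_DH^1(\gamma_D,\Lambda)$. Let $k_2$ be the index of $\res H^1(U,\Lambda)$ in $J\cap\res H^1(U,\Lambda_\Q)$; it is finite. Subtracting an integral class from $k_2\alpha$, we obtain $\alpha'\in\ker(\res)$ mapping to $k_1k_2\beta$. By Step 1, $k_1$ and $k_2$ are bounded.

\step{4}{We show that $k_0k_1k_2\tau=0$.}
Let $U_0\subset U$ be a dense open set over which $f$ is smooth, and let $C$ be its intersection with a general complete intersection curve. The class $\alpha'|_C$ vanishes around every puncture. So it comes from $H^1_c(C,R^1f_*\Q)$ and has weight at most $2$. Restriction from $U_0$ to $C$ is an injective morphism of mixed Hodge structures on $H^1$. By strictness, $\alpha'\in W_2H^1(U_0,R^1f_*\Q)$.

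The Leray spectral sequence degenerates and is compatible with mixed Hodge structures \cite{Ara}. It gives a surjective morphism
\[\ker\big(H^2(f^{-1}U_0,\Q)\to H^2(F,\Q)\big)\to H^1(U_0,R^1f_*\Q).\]
By strictness again, $\alpha'$ lifts to a class of weight $2$. Such a class extends to a smooth compactification, where it is the class of a $\Q$-divisor because $h^2(\mathcal O_X)=0$. A multiple of this divisor is algebraically trivial on $F$, so it defines a point of $P(K)$. The class of this point in $H^1(U_0,\Lambda_\Q)$ is a nonzero integer times $\alpha'$. Thus $k_1k_2\beta$ lies in the first term of \eqref{kummer}, as required.
\end{proof}

\begin{corollary}\label{family}
There are a projective family $\cY\to S$ of finite type, an open set $\cU\subset\cY$, and a smooth projective family $\cW^\circ\to\cU$ of manifolds with numerically trivial canonical class, with a relatively ample line bundle $\mathcal A$, such that the following holds. For each $(f,e)$ there is $s\in S$ with $Y\simeq\cY_s$ such that $X_\eta$ is isomorphic to the generic fiber of $\cW_s^\circ\to\cU_s$, and the class of $\mathcal A$ is a positive integer multiple of $e$.
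\end{corollary}

\begin{proof}
Replace $e$ by $ke$ and enlarge $c$. By Proposition~\ref{lift}, we get a $K$-point of a stratum $[T/\Gamma]$ of $\mathcal M$. For $D$ as in Lemma~\ref{good}(2), the line bundle extends to the smooth model. So the point extends to $\mathcal O_D^{sh}$, and the $\Gamma$-cover is unramified along $D$. Now apply Lemma~\ref{stack} and pull back the universal family.
\end{proof}

\section{Finiteness of models}\label{s5}

The next theorem makes no assumption on the type of the smooth fiber. In particular it allows irregular fibers; compare \cite[Question 1.6]{JJZ}.

\begin{theorem}\label{criterion}
Fix $n$ and $c$. The fibrations in $\fB(n,c)$ for which some ample divisor $L$ has a $c$-decomposition form a bounded family.
\end{theorem}

\begin{proof}
Write $L|_F\equiv\sum a_ie_i$ and apply Corollary~\ref{family} to $e=\sum e_i$.

\step{0}{We prepare the family.}
By Noetherian induction we may assume that $S$ is smooth and irreducible, that the points $s$ which occur are dense, that $\cY$ is normal, and that $\cU$ is smooth over $S$. We may also shrink $\cU$. Choose a compactification $\cW\to\cY$ of $\cW^\circ\to\cU$ which is smooth and projective over $S$.

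The fibers $\cW_s$ have $h^1(\mathcal O)=h^2(\mathcal O)=0$, so $\Pic(\cW_s)_\Q=H^2(\cW_s,\Q)$. After a finite base change, $\Pic(\cW)_\Q\to\Pic(\cW_s)_\Q$ is therefore onto for all $s$. The same argument applies to a resolution of $\cY$, since holomorphic forms pull back injectively. Shrinking $\cU$, we may thus assume that $\Pic(\cU_s)_\Q=0$ for all $s$.

Let $\mathbf F$ be the generic fiber of $\cW\to\cY$, defined over $\mathbf K=\C(\cY)$. The space $V=\Pic(\mathbf F)_\Q$ is finite-dimensional, and the specialization maps $V\to\Pic(X_\eta)_\Q$ are onto. Let $V_0\subset V$ be the subspace of numerically trivial elements. By parallel transport, $V/V_0$ is the invariant part of $H^2(F,\Q)$, for each of our fibrations.

\step{1}{We show that the classes $e_i$ lift to a fixed finite set of semiample elements of $V$.}
By \cite[Theorem 1.2]{BD}, in a smooth projective family of manifolds with $K\equiv0$, a divisor class which is semiample on one fiber is semiample on the nearby fibers. So $e_i$ is semiample on the geometric generic fiber. Averaging over Galois conjugates, we lift $e_i$ to a semiample $\Q$-divisor $D_i\in V$.

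Both $e_i$ and $\mathcal A-e_i$ are nef on $\mathbf F$. These conditions define a compact set, and $e_i$ is integral. Hence only finitely many classes $e_i\in V/V_0$ occur. We fix one lift of each.

\step{2}{We move $L$ into a fixed cone by a translation.}
Put $\mathbf G=\Aut^0(\mathbf F)$. For $x\in\mathbf G(\mathbf K)$ and $D\in V$, write $x^*D=D+\phi_{[D]}(x)$. This defines a bilinear map
\[\phi\colon (V/V_0)\times\mathbf G(\mathbf K)_\Q\to V_0,\]
and $\phi_a$ is an isomorphism when $a$ is ample. Choose $x_1,\dots,x_t\in\mathbf G(\mathbf K)$ forming a basis of $\mathbf G(\mathbf K)_\Q$. For $J\subset\{1,\dots,t\}$, put $x_J=\sum_{j\in J}x_j$.

Let $\mathbf L\in V$ be a lift of $L|_{X_\eta}$. Its class $a=\sum a_ie_i$ is ample. So $\mathbf L=\sum a_iD_i+\phi_a(x)$ for some $x\in\mathbf G(\mathbf K)_\Q$. Write $x=x'+x''$ with $x'\in\sum\Z x_j$ and $x''\in\sum[0,1]x_j$. Then
\[(-x')^*\mathbf L=\sum a_i\big(D_i+\phi_{e_i}(x'')\big).\]
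As $x''$ is a convex combination of the $x_J$, this is a nonnegative combination of the semiample divisors $x_J^*D_i$.

Represent positive multiples of these finitely many divisors by general members $G_1,\dots,G_p$ of free linear systems on $\mathbf F$, and use the same names for their closures. Shrink $\cU$ so that the $x_j$ act on $\cW^\circ$ and the $G_l$ are semiample over $\cU$. For each $X$, compose its birational identification with $\cW_s$ with the translation just found. Then $L|_{X_\eta}$ is $\Q$-linearly equivalent to a nonnegative combination of the $G_l$.

\step{3}{We realize $X$ as a log canonical model.}
Shrink $\cU$ so that its complement is the support of an effective Cartier divisor $Q$. After a base change and a new choice of $\cW$, we may assume that
\[\Sigma=\sum G_l+(\cW\setminus\cW^\circ)\]
has simple normal crossings over $S$, and that the components of $\cW\setminus\cW^\circ$ have irreducible fibers over $S$.

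Let $W=\cW_s$, and let $p$ and $q$ be the maps from a common resolution to $X$ and $W$. Since $W$ is smooth and $K_X$ is nef over $Y$, the negativity lemma shows that $W\drar X$ is a birational contraction.

A vertical prime divisor meeting $\cW_s^\circ$ is, on $\cW_s^\circ$, the pull-back of a divisor on $\cU_s$. Since $\Pic(\cU_s)_\Q=0$, Step 2 shows that
\[q_*p^*(L+bf^*Q)\sim_\Q\Theta_s\]
for some $b\gg0$ and some effective $\Q$-divisor $\Theta$ supported on $\Sigma$. Choose a rational $\epsilon>0$ with $\epsilon\Theta\le\frac12\Sigma$. As $X$ is canonical,
\[K_W+\epsilon\Theta_s\sim_\Q q_*p^*\big(K_X+\epsilon(L+bf^*Q)\big)+E,\]
where $E$ is effective and exceptional over $X$. The divisor $K_X+\epsilon(L+bf^*Q)$ is ample over $Y$. Hence $X$ is the log canonical model of $(W,\epsilon\Theta_s)$ over $Y$.

\step{4}{Conclusion.}
For every real divisor $0\le\Delta\le\frac12\Sigma$, the pair $(\cW,\Delta)$ is klt and $K_{\cW}+\Delta$ is semiample over $\cU$. So the pair has a good minimal model over $\cY$ \cite[Theorem 1.1]{HX}; see \cite{Has} for real coefficients. When every pair in a rational polytope has a good minimal model, the pairs have only finitely many ample models \cite[\S5]{MZ}. Let $\mathcal X_1,\dots,\mathcal X_N$ be those which are birational to $\cW$.

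Fix a common resolution of $\cW$ and the $\mathcal X_j$. Shrink $S$ so that the $\mathcal X_j$ have normal fibers, the maps are birational on each fiber, and exceptional divisors restrict to exceptional divisors. This choice does not depend on $\Delta$. Whenever $\mathcal X_j$ is the log canonical model of $(\cW,\Delta)$, its fiber over $s$ is then the log canonical model of $(\cW_s,\Delta_s)$.

The divisor $K_{\cW}+\epsilon\Theta$ is ample on $\mathbf F$, so its ample model is one of the $\mathcal X_j$. By Step 3, $X\simeq\mathcal X_{j,s}$ over $Y$.
\end{proof}

\section{Fibers of general type}\label{s6}

We say that a rational fibration of an $n$-fold $X$ has \emph{degree at most $c$} if some rational map $X\drar\PP^{n+1}$ sends its general fiber birationally onto a variety of degree at most $c$.

\begin{proposition}\label{enlarge}
Fix $n$ and $v$. Let $X$ be a projective terminal $n$-fold with $K_X\equiv0$. Let $X\drar Z$ be a rational fibration with $\dim Z>0$ whose general fiber is of general type and has volume at most $v$. Then there is a rational fibration $X\drar Z_1$ with $\dim Z_1<\dim Z$ whose degree is bounded in terms of $n$ and $v$.
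\end{proposition}

\begin{proof}
We use the moduli theory of stable varieties \cite{Kol23}.

\step{1}{We choose the moduli data.}
Canonical models of dimension less than $n$ and volume at most $v$ form a separated Deligne--Mumford stack of finite type. Stratify it by stacks $[T/\Gamma]$. After refining the stratification and replacing $T$ by \'etale covers, the universal family on each $T$ extends to a $\Gamma$-equivariant stable family $\mathcal C\to\overline T$, with $\overline T$ smooth and projective.

This family has maximal variation and canonical general fiber, so $K_{\mathcal C/\overline T}$ is big \cite[Proposition 2.15]{PX}. Fix a very ample divisor $A$ on $\overline T/\Gamma$, and use the same letter for its pull-backs. For some $\ell>0$, the divisor $\ell K_{\mathcal C/\overline T}$ is Cartier, and there are invariant sections $s_1,s_2$ of $\ell K_{\mathcal C/\overline T}-A$ which are linearly independent on the generic fiber. Shrinking $T$, we may assume that they are independent on every fiber over $T$. Put $\delta=1/(2\ell|\Gamma|)$.

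There are finitely many strata. We fix the one containing the canonical model of the generic fiber of $X\drar Z$.

\step{2}{We compare canonical divisors.}
Choose a smooth projective model of $Z$ such that $Z\to\overline T/\Gamma$ is a morphism, the preimage $\Delta_2$ of the boundary is a divisor, and the $\Gamma$-cover $\widetilde Z\to Z$ is \'etale outside a simple normal crossing divisor $\Delta=\Delta_1+\Delta_2$. Here $\Delta_1$ consists of the components of the branch divisor not contained in $\Delta_2$.

Put $\widetilde X=\mathcal C\times_{\overline T}\widetilde Z$ and $X_1=\widetilde X/\Gamma$. The morphism $g\colon X_1\to Z$ is birational to the given fibration. Let $\widetilde\Delta$, $\widetilde D$ and $D$ be the reduced preimages of $\Delta$ in $\widetilde Z$, $\widetilde X$ and $X_1$.

The pair $(\widetilde Z,\widetilde\Delta)$ is locally a finite quotient of a normal crossing pair. So $(\widetilde X,\widetilde D)$ is log canonical \cite[Theorem 4.54]{Kol23}, and hence so is $(X_1,D)$. We have
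\[K_{X_1}+D=\Omega+g^*(K_Z+\Delta),\]
where $\Omega$ pulls back to $K_{\widetilde X/\widetilde Z}$. Since $\ell|\Gamma|(K_{X_1}+D)$ is Cartier, the log discrepancy $a(E)$ of a divisor $E$ over $(X_1,D)$ is either $0$ or at least $\delta$. We claim that, for every $E$,
\begin{equation}\label{disc}
a(E)+\mult_Eg^*\big((1-\delta)\Delta_1+\Delta_2\big)\ge1.
\end{equation}

If the center of $E$ on $Z$ is not in $\Delta$, this holds because $X_1$ is canonical over $Z\setminus\Delta$. It is clear if the center lies in $\Delta_2$. Otherwise $b=\mult_Eg^*\Delta_1\ge1$, and \eqref{disc} holds unless $a(E)=0$ and $b=1$.

In that case the center lies on a single component of $\Delta$. Over its generic point, $\widetilde Z$ and $\widetilde\Delta$ are smooth and the fibers of $\widetilde X$ are canonical. So $(\widetilde X,\widetilde D)$ and $(X_1,D)$ are plt there, and $E$ is a component of $D$. The inertia group of a corresponding component of $\widetilde\Delta$ is nontrivial. It acts faithfully on the fibers over that component, because the stabilizer in $\Gamma$ of a point $t\in T$ is $\Aut(\mathcal C_t)$. Hence $\widetilde X\to X_1$ is unramified along $E$, and $b$ is the order of the inertia group. This contradicts $b=1$, and \eqref{disc} is proved.

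Let $\widehat X$ be a common resolution of $X$ and $X_1$. Omitting pull-backs, \eqref{disc} says that
\begin{equation}\label{ineq}
K_{\widehat X}\ge\Omega+K_Z+\delta\Delta_1.
\end{equation}

\step{3}{We show that $K_Z+\delta(\Delta_1+A)$ is not pseudo-effective.}
The sections $s_i$ give effective divisors $N_i\sim_\Q\ell\Omega-A$ on $\widehat X$. Their difference is the divisor of a nonconstant rational function, so the push-forward of $N_1$ to $X$ is nonzero. If $K_Z+\delta(\Delta_1+A)$ were pseudo-effective, then by \eqref{ineq} so would be $K_{\widehat X}-N_1/\ell$. Pushing forward to $X$ contradicts $K_X\equiv0$.

\step{4}{We construct $Z_1$.}
Take $A$ general in its free linear system on $Z$. The pair $(Z,\delta(\Delta_1+A))$ is then $\frac12$-log canonical. By Step 3, its minimal model program ends with a Mori fiber space $Z'\to Z_1$. A general fiber $G$ is a $\frac12$-log canonical Fano variety, so it is bounded \cite{Bir21}.

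As $-K_G-\delta(\Delta_1+A)|_G$ is ample, the transforms of $\Delta_1$ and $A$ have bounded anticanonical degree on $G$. So $G\drar T/\Gamma$ has bounded degree, and hence the transform of $\Delta_2$ has bounded degree on $G$ as well. Since $Z\drar Z'$ extracts no divisors, the $\Gamma$-cover of $G$ has branch divisor of bounded degree.

We may assume that $\widehat X$ maps to $Z'$. Let $h\colon\widehat F\to G$ be the part over $G$. By Lemma~\ref{stack}, $h$ is birational over $G$ to a member of a bounded family of morphisms with smooth source and general fiber of general type. So there are bounded positive integers $a,b$ such that $|aK_{\widehat F}-bh^*K_G|$ maps $\widehat F$ birationally onto a variety of bounded degree. This linear system does not depend on the smooth model.

It is the restriction of the linear system of $aK_{\widehat X}-bK_{Z'}$ twisted by a sufficiently ample divisor from $Z_1$. A general projection to $\PP^{n+1}$ shows that $X\drar Z_1$ has bounded degree.
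\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{main}]
The Betti numbers of $F$ are bounded, because the factors of its cover have finitely many topological types. By \cite{FM}, the moduli b-divisor of $f$ has bounded Cartier index. The coefficients of $B$ lie in a fixed DCC set \cite{HMX14}, and $K_Y+B+M\sim_\Q0$. By the global ACC \cite[Theorem 1.6]{BZ}, the generalized klt pair $(Y,B+M)$ is generalized $\epsilon$-log canonical for a fixed $\epsilon>0$. In particular $t_D\ge\epsilon$ for all $D$. Proposition~\ref{decomp} and Theorem~\ref{criterion} now give:
\begin{itemize}
\item[$(\dagger)$] a subset of $\mathfrak F^n_{\cZ}$ whose bases are bounded is bounded.
\end{itemize}

Suppose that $\dim Y\le2$ and that $Y$ is not rationally connected. We have $h^1(\mathcal O_Y)=h^2(\mathcal O_Y)=0$, and $Y$ carries a klt boundary $\Delta$ with $K_Y+\Delta\sim_\Q0$ \cite{Amb}. So $Y$ is an Enriques surface with Du Val singularities. These are bounded \cite[Theorem 6.3]{FHS}, and $(\dagger)$ applies. From now on $Y$ is rationally connected.

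(1) Rationally connected generalized $\epsilon$-log canonical Calabi--Yau pairs of fixed dimension are bounded in codimension $1$ \cite[Theorems 1.6 and 1.7]{Bir23}. Let $Y\drar Y'$ be an isomorphism in codimension $1$ with $Y'$ bounded, and let $Y^\circ$ be a common big open set.

Choose a projective $\Q$-factorial terminal variety over $Y'$ which agrees with $X$ over $Y^\circ$. By \cite[Theorem 1.1]{HX} it has a good minimal model $X'$ over $Y'$, which still agrees with $X$ over $Y^\circ$. The divisor on $X'$ of the volume form of $X$ is effective, supported over $Y'\setminus Y^\circ$, and semiample over $Y'$. So it is the pull-back of an effective, exceptional and relatively nef $\Q$-divisor on a birational model of $Y'$. By the negativity lemma it is zero.

Thus $X'\to Y'$ belongs to $\mathfrak F^n_{\cZ}$, and $X'$ is isomorphic to $X$ in codimension $1$. By $(\dagger)$, the fibrations $X'\to Y'$ are bounded.

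(2) Apply \cite{Amb} to the geometric generic members of a family in which the fibrations $X'\to Y'$ are dense, and spread out. By Noetherian induction, there is a fixed $N$ such that each $Y'$ has a klt boundary $\Delta'$ with $N(K_{Y'}+\Delta')\sim0$. Its strict transform $\Delta$ on $Y$ is a klt boundary with $N(K_Y+\Delta)\sim0$.

Under $\GMM_m$, the rationally connected projective klt pairs of dimension at most $m$ with $N(K_Y+\Delta)\sim0$ are bounded \cite[Theorem 1.4]{Xu}. We conclude by $(\dagger)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Let $X$ be irreducible and let $X\to Y$ be a fibration. If $Y$ were not rationally connected, then $X$ would dominate a non-uniruled variety of dimension strictly between $0$ and $n$. By \cite[Theorem 14]{KL}, a quasi-\'etale cover of $X$ would be a nontrivial product, contradicting irreducibility.

Since $X$ is terminal, a general fiber of dimension at most $2$ is smooth. So all the fibrations in the statement are of type $\emptyset$, and Theorem~\ref{main} applies. A bounded family has finitely many topological types, by generic topological triviality.
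\end{proof}

\begin{proof}[Proof of Theorem~\ref{genus}]
We first show how to make a rational fibration regular. Let $X\drar Y$ be a rational fibration with $\dim Y>0$ whose general fiber has Kodaira dimension $0$. By $\GMM_{n-1}$, that fiber has numerical dimension $0$. Let $P$ be the movable divisor on $X$ given by a general very ample divisor on $Y$.

Since $X$ is terminal, the pull-back of $K_X+\epsilon P$ to a resolution $\widehat X\to Y$ is at most $K_{\widehat X}$ plus a pull-back from $Y$, for small $\epsilon>0$. Easy addition gives $\kappa_\sigma(P)\le\dim Y\le\kappa(P)$. So $(X,\epsilon P)$ has a good minimal model $X'$ \cite[Theorem 4.3]{GL}. As $P$ is movable, $X\drar X'$ is an isomorphism in codimension $1$. Thus $X'$ is an irreducible Calabi--Yau variety with a fibration $X'\to Y'$ birational to $X\drar Y$. As in the previous proof, $Y'$ is rationally connected.

Now suppose that $X$ has a rational fibration with fibers of general type and volume at most $v$. If a fibration has bounded degree and its fibers are of general type, then their volume is bounded. So we may apply Proposition~\ref{enlarge} repeatedly. After fewer than $n$ steps we reach a fibration $X\drar Z$ of bounded degree such that either $Z$ is a point, or $\dim Z>0$ and the general fiber is not of general type. In the first case $X$ is birationally bounded.

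In the second case the fibers have nonnegative Kodaira dimension. Let $X\drar Y$ be the relative Iitaka fibration over $Z$. The images in $\PP^{n+1}$ of the fibers over $Z$ have resolutions lying in finitely many smooth families. By invariance of plurigenera, their Iitaka fibrations are induced by those of the families. Hence $X\drar Y$ also has bounded degree.

Construct $X'\to Y'$ as above, with general fiber $F'$, and let $A$ be the strict transform on $X'$ of a general hyperplane of $\PP^{n+1}$. The images of the fibers $F'$ in $\PP^{n+1}$ are bounded. Resolve them in families and take relative minimal models \cite[Theorem 1.2]{HMX18}. After stratifying, this bounds a minimal model of $F'$ together with the transform of a general hyperplane section. That model is isomorphic to $F'$ in codimension $1$. So $A|_{F'}$ is big and has bounded volume.

By \cite[Corollary 1.9]{JJZ}, the $n$-folds with canonical singularities and $K\sim0$ which are fibered over a rationally connected base, and carry an integral divisor of bounded positive volume on the general fiber, are bounded in codimension $1$. This proves the second assertion.

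Suppose that the fibering genus is at most $g$. It is not $0$, since $X$ is not uniruled. If it is $1$, we make the fibration regular and apply Theorem~\ref{main}(1). Otherwise we apply the second assertion with $v=2g-2$. Conversely, a birationally bounded $n$-fold is birational to a variety of bounded degree, and a general linear projection to $\PP^{n-1}$ fibers it in curves of bounded genus.
\end{proof}

\end{document}
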